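\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathfrak B}
\newcommand{\Z}{\mathfrak Z}
\newcommand{\Hf}{\mathfrak H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\title[Weyl's law for rough cavities]{Compactness and Weyl's law for Maxwell's equations on rough domains: The de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maxwell compactness property, Weyl's law, Hodge Laplacian, regular decomposition, H\"older domains}
\subjclass[2020]{35P20, 35Q61, 58A14}

\begin{document}

\begin{abstract}
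Weyl's law for the resonant frequencies of a perfectly conducting cavity is known for Lipschitz domains. We determine how rough the cavity may be, working with differential forms of any degree in $\R^n$. We first prove the Maxwell compactness property on every bounded domain with continuous boundary. On domains of class $C^{0,\alpha}$, $0<\alpha<1$, we then prove Weyl's formula with remainder $O(\lambda^{(n-1)/\alpha})$ and show that this order is attained. In particular, Weyl's law holds for all three-dimensional cavities of class $C^{0,\alpha}$ if and only if $\alpha>2/3$. On Lipschitz domains we obtain the remainder $O(\lambda^{n-1}\log\lambda)$ and two-term asymptotics for Riesz means of every positive order. The main tool comes from a posteriori error analysis in finite element exterior calculus: the error of a smoothing operator is split into a small form and the exterior derivative of a small form.
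\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the resonant frequencies of a perfectly conducting cavity $\Omega\subset\R^3$ with rough walls. These are the numbers $\omega>0$ for which
\begin{equation}\label{eq1-1}
\curl\curl E=\omega^2E\ \hbox{ in }\Omega,\qquad E\times\nu=0\ \hbox{ on }\partial\Omega
\end{equation}
has a nontrivial solution. Answering a question from the theory of black-body radiation, Weyl \cite{We12} showed for smooth cavities that the number $N(\lambda)$ of frequencies $\omega\le\lambda$ satisfies
\begin{equation}\label{eq1-2}
N(\lambda)\sim\frac{|\Omega|}{3\pi^2}\lambda^3 .
\end{equation}
For a rough cavity two questions arise. One is whether the frequencies are discrete at all, which is the content of the \emph{Maxwell compactness property}. The other is whether \eqref{eq1-2} persists, and with what error.

Both questions are settled for the Neumann Laplacian, which serves as a model. Rellich's theorem holds whenever $\Omega\subset\R^n$ is bounded and of class $C^0$, that is, locally the subgraph of a continuous function. If $\Omega$ is of class $C^{0,\alpha}$ with $0<\alpha<1$, Netrusov and Safarov \cite{NS05} proved that the number of eigenvalues below $\lambda^2$ is
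\begin{equation}\label{eq1-3}
c_n|\Omega|\lambda^n+O(\lambda^{(n-1)/\alpha}),\qquad c_n=(2\pi)^{-n}|B(0,1)|,
\end{equation}
and that the exponent is optimal. For Lipschitz domains the remainder is $O(\lambda^{n-1}\log\lambda)$, and a second term proportional to $|\partial\Omega|$ appears in the heat trace \cite{Br93} and in Riesz means of any positive order \cite{FL25}. These results rest on Dirichlet--Neumann bracketing or on pointwise heat kernel bounds, and neither carries over to \eqref{eq1-1}. Cutting the domain enlarges the infinite-dimensional kernel of $\curl$, which destroys monotonicity of the positive eigenvalues. Eigenfields, moreover, may be unbounded already on polyhedra.

We prove the corresponding results for every operator in the de Rham complex. Let $N_k(\lambda)$ count the positive eigenvalues $\omega^2\le\lambda^2$ of $d^*d$ on $k$-forms, $0\le k\le n-1$. For $n=3$ we have $N_1=N$.
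\begin{enumerate}
\item The compactness property holds on every bounded domain of class $C^0$ (Theorem \ref{t-comp}).
\item On domains of class $C^{0,\alpha}$,
\[
N_k(\lambda)=\binom{n-1}{k}c_n|\Omega|\lambda^n+O(\lambda^{(n-1)/\alpha}),
\]
with an additional factor $\log\lambda$ in the remainder if $\alpha=1$ (Theorem \ref{t-weyl}).
\item For every $\alpha<1$ and $k\le n-2$ this remainder is attained (Theorem \ref{t-sharp}). Hence \eqref{eq1-2} holds throughout the class $C^{0,\alpha}$ exactly when $\alpha>2/3$.
\item On Lipschitz domains, Riesz means of every positive order have a two-term expansion (Theorem \ref{t-two}). For \eqref{eq1-1} the surface term is zero.
\end{enumerate}

We now place these statements in the literature. Maxwell compactness was established by Weck \cite{We74} and Weber \cite{We80} under cone conditions, and by Picard \cite{Pi84} on weakly Lipschitz domains; see \cite{BPS16} for mixed boundary conditions. Certain cusps and other singularities were admitted in \cite{Wi93,PWW01}. We know of no result covering all continuous boundaries, or all H\"older boundaries. (The class $C^0$ and the weakly Lipschitz class do not contain one another.) Birman and Solomyak \cite{BS87} proved \eqref{eq1-2} on Lipschitz domains. Their theorem was extended to nonsmooth coefficients and to higher dimensions in \cite{BF07,Fi14}, and Veniaminov \cite{Ve10} gave a power-saving remainder estimate. To our knowledge, neither a Weyl law on H\"older domains nor the remainder $O(\lambda^2\log\lambda)$ on Lipschitz domains was available for \eqref{eq1-1}. The vanishing of the surface term is classical for smooth cavities \cite{BB71}. The degrees $k=0$ and $k=n-1$ are the Neumann and Dirichlet Laplacians, for which our statements are known, so the new cases are $1\le k\le n-2$.

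Our method comes from the a posteriori error analysis of Demlow and Hirani \cite{DH14}, which builds on work of Sch\"oberl \cite{Sc08} and of Christiansen and Winther \cite{CW08}. Demlow and Hirani take a commuting quasi-interpolant $\Pi_h$, which near a natural boundary averages over sets shifted into the domain, and write
\begin{equation}\label{eq1-4}
v-\Pi_hv=d\varphi+z,\qquad \varphi\hbox{ and }z\hbox{ of size }O(h)\hbox{ in }L_2 .
\end{equation}
They then test a residual against \eqref{eq1-4} and integrate by parts. We test $v$ itself against such a splitting. This shows that a form of frequency much less than $1/h$ is controlled by its smoothed version, so eigenvalues can be counted by the Hilbert--Schmidt norm of the smoothing operator. In \cite{DH14}, \eqref{eq1-4} is derived from an $H^1$ regular decomposition, which uses the Lipschitz hypothesis. We obtain it from homotopy formulas instead, with constants that do not depend on the modulus of continuity of the boundary. That modulus enters only through the size of the kernel.

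Section \ref{sec2} derives eigenvalue bounds from \eqref{eq1-4} in a Hilbert complex. Section \ref{sec3} constructs the smoothing operator and proves compactness. Remainder estimates are proved in Section \ref{sec4} and shown to be sharp in Section \ref{sec5}. Section \ref{sec6} identifies the surface term, and Section \ref{sec7} restates the results for $n=3$ in vector notation.

\section{Hilbert complexes and abstract eigenvalue bounds}\label{sec2}

\subsection{Hilbert complexes and the abstract Hodge Laplacian}
The facts in this subsection may be found in \cite{BL92,AFW10}. Let $W=\bigoplus_{k=0}^nW^k$ be a graded Hilbert space, and let $d$ be a closed, densely defined operator of degree one with $d\circ d=0$. We write $V$ and $V^*$ for the domains of $d$ and $d^*$. The kernel and range of $d$ in $W^k$ are $\Z^k$ and $\B^k$, and $\Hf^k=\Z^k\cap\B^{k\perp}$ is the space of harmonic forms. The operator $D=d+d^*$ is self-adjoint on $V\cap V^*$, with
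\[
\|Dv\|^2=\|dv\|^2+\|d^*v\|^2 .
\]
The Hodge Laplacian $L=D^2$ preserves degrees.

The complex has the \emph{compactness property} if $V\cap V^*$, with the graph norm, embeds compactly in $W$. In that case $\B^k$ is closed, $\Hf^k$ has finite dimension, and $W^k=\B^k\oplus\Hf^k\oplus\Z^{k\perp}$. Each summand has an orthonormal basis of eigenvectors, $Lu_j=\omega_j^2u_j$ with $\omega_j\ge0$. The map $u_j\mapsto du_j/\omega_j$ takes such a basis of $\Z^{k\perp}$ to one of $\B^{k+1}$. Let $M_k(\lambda)$ and $N_k(\lambda)$ count the $\omega_j\le\lambda$ belonging to $W^k$ and to $\Z^{k\perp}$, respectively. With $N_{-1}=0$,
\begin{equation}\label{eq2-1}
M_k(\lambda)=\dim\Hf^k+N_k(\lambda)+N_{k-1}(\lambda).
\end{equation}
We denote by $P_\lambda$ the spectral projection of $D$ for $[-\lambda,\lambda]$, and by $\|\cdot\|_\HS$ the Hilbert--Schmidt norm.

\subsection{Abstract bounds}
Call a family of bounded operators $S_h$ on $W$, $0<h\le h_0$, \emph{admissible} with constant $A\ge1$ if for every $v\in V$ there are $\varphi\in V$ and $z\in W$ with
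\begin{equation}\label{eq2-2}
v-S_hv=d\varphi+z,\qquad \|\varphi\|\le Ah\|v\|,\qquad \|z\|\le Ah(\|v\|+\|dv\|).
\end{equation}

\begin{lemma}\label{lem-abs}
Assume that $S_h$ is admissible and that each $S_h$ is compact. Then the complex has the compactness property. Let in addition $\lambda\ge1$ and $h=1/(10A\lambda)\le h_0$. Let $X$ be a bounded operator which preserves $V\cap V^*$ and satisfies $\|DXu\|\le2\lambda\|Xu\|$ for every eigenvector $u$ of $D$ with eigenvalue in $[-\lambda,\lambda]$. Then
\begin{equation}\label{eq2-3}
\|XP_\lambda\|_\HS\le2\|S_hX\|_\HS .
\end{equation}
\end{lemma}

\begin{proof}
For $v\in V\cap V^*$, pairing \eqref{eq2-2} with $v$ gives $\|v\|^2=\la v,S_hv\ra+\la d^*v,\varphi\ra+\la v,z\ra$. Thus
\begin{equation}\label{eq2-4}
\|v\|\le\|S_hv\|+Ah(\|v\|+2\|Dv\|).
\end{equation}
If $v_i\rightharpoonup0$ in $V\cap V^*$, then $S_hv_i\to0$, and so $\limsup\|v_i\|\le Ch$ for every $h$. This proves compactness.

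Next apply \eqref{eq2-4} to $v=Xu$. Since $Ah(1+4\lambda)\le1/2$, we get $\|Xu\|\le2\|S_hXu\|$. Square this inequality and sum over an orthonormal basis of the range of $P_\lambda$ consisting of eigenvectors of $D$.
\end{proof}

\section{The de Rham complex and smoothing operators}\label{sec3}

\subsection{The de Rham complex}
Let $\Omega\subset\R^n$, $n\ge2$, be bounded and open. We take $W^k=L_2\Lambda^k(\Omega)$, and let $V$ consist of all forms whose distributional exterior derivative lies in $L_2$. This gives natural boundary conditions. The Hodge star converts all results into results for essential boundary conditions. On $C_0^\infty$ forms $L$ acts as $-\Delta$ in each component, so eigenforms are smooth in $\Omega$.

Let $\chi$ be bounded and Lipschitz. Multiplication by $\chi$ preserves $V$ and hence, by duality, $V^*$. With $\iota$ denoting contraction, we have pointwise
\begin{equation}\label{eq3-1}
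|D(\chi v)-\chi Dv|=|d\chi\wedge v-\iota_{\nabla\chi}v|=|\nabla\chi|\,|v| .
\end{equation}
Below, $a\lesssim b$ means $a\le Cb$ with $C$ independent of $h$, $\lambda$, and the points and forms involved. We set $\rho(x)=\dist(x,\partial\Omega)$.

\subsection{Domains with continuous boundary}
We say that $\Omega$ is of class $C^0$ if $\partial\Omega$ is covered by finitely many open cylinders $U_1,\dots,U_m$ with the following property. In orthonormal coordinates $(x',x_n)$ adapted to $U_a$,
\[
\Omega\cap U_a=\{x\in U_a:x_n<\Gamma_a(x')\},
\]
where $\Gamma_a$ is continuous and its graph stays away from the two ends of the cylinder. The domain is of class $C^{0,\alpha}$ if each $\Gamma_a$ is H\"older continuous with exponent $\alpha\in(0,1]$.

Let $e_a$ be the direction of $x_n$ in $U_a$. Put $U_0=\Omega$, and let $e_0$ be any unit vector. Fix open sets $U_a'\Subset U_a$ and nonnegative $\psi_a\in C_0^\infty(U_a')$ with $\sum_{a=0}^m\psi_a=1$ on $\overline\Omega$. There is $h_0\in(0,1]$ such that $x-se_a\in\Omega$ whenever $x\in\overline{\Omega\cap U_a'}$ and $0<s\le2h_0$. By compactness,
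\begin{equation}\label{eq3-2}
\kappa(h):=\inf\{\rho(x-se_a):0\le a\le m,\ x\in\Omega\cap U'_a,\ h\le s\le2h\}>0 .
\end{equation}

Suppose that $\Omega$ is of class $C^{0,\alpha}$. If $x\in\Omega\cap U_a$ and $y\in\partial\Omega\cap U_a$, then $\Gamma_a(x')-x_n\lesssim|x-y|^\alpha$. Hence, for $x\in\Omega$ in a fixed compact subset of $U_a$,
\begin{equation}\label{eq3-3}
\rho(x)\le\Gamma_a(x')-x_n\lesssim\rho(x)^\alpha .
\end{equation}
It follows that
\begin{equation}\label{eq3-4}
\kappa(h)\gtrsim h^{1/\alpha},\qquad |\{x\in\Omega:\rho(x)<s\}|\lesssim s^\alpha .
\end{equation}

\subsection{A regular decomposition of the smoothing error}
We compose two operators which commute with $d$. The first mollifies at a variable radius, as in \cite{CW08}. The second averages inward translations, and takes the place of the shifted control volumes of \cite{Sc08,DH14}.

\begin{lemma}\label{lem-S}
Let $\Omega$ be of class $C^0$. There is an admissible family $S_h$ of integral operators whose kernels satisfy
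\begin{equation}\label{eq3-5}
\int_\Omega|S_h(x,y)|^2\,dx\lesssim h^{-1}\min(h,\rho(y))^{1-n}\,{\bf 1}_{\{\rho(y)\ge\kappa(h)/2\}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\frac12\min(h,\rho)$ in $\Omega$ and $r=0$ elsewhere. This function has Lipschitz constant $1/2$. For $|y|\le1$ and $0\le t\le1$, the map $F_{t,y}(x)=x+tr(x)y$ is therefore a bi-Lipschitz homeomorphism of $\Omega$, and the pullbacks $F_{t,y}^*$ are uniformly bounded in $L_2$. With $B=B(0,1)$, define
\[
Jv=\frac1{|B|}\int_BF_{1,y}^*v\,dy,\qquad
Kv=-\frac r{|B|}\int_B\int_0^1F_{t,y}^*(\iota_yv)\,dt\,dy .
\]
Then $\|K\|\lesssim h$, and Cartan's homotopy formula gives
\begin{equation}\label{eq3-6}
v-Jv=dKv+Kdv,\qquad v\in V.
\end{equation}
To justify this, first let $v$ be smooth in $\Omega$. The formula is classical when $r$ is smooth. Mollifying $r$ gives uniform convergence of $r$ and bounded a.e.\ convergence of $\nabla r$, so the formula passes to the limit in the sense of distributions. Forms that are smooth in $\Omega$ are dense in $V$ by the Meyers--Serrin argument, and \eqref{eq3-6} follows.

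On $\Omega\cap U_a'$ define
\[
T_av(x)=\frac1h\int_h^{2h}v(x-se_a)\,ds,\qquad
H_av(x)=\frac1h\int_h^{2h}\!\!\int_0^s\iota_{e_a}v(x-te_a)\,dt\,ds .
\]
As maps from $L_2(\Omega)$ to $L_2(\Omega\cap U_a')$, these satisfy $\|T_a\|\le1$ and $\|H_a\|\le2h$. We have $dT_a=T_ad$, and the identity $\partial_{e_a}=d\iota_{e_a}+\iota_{e_a}d$ gives $v-T_av=dH_av+H_adv$. Setting $G_a=H_a+T_aK$, we thus find
\[
v-T_aJv=dG_av+G_adv\quad\hbox{in }\Omega\cap U_a',\qquad \|G_a\|\lesssim h .
\]
Now let $S_h=\sum_a\psi_aT_aJ$. Then \eqref{eq2-2} holds with
\[
\varphi=\sum_a\psi_aG_av\in V,\qquad z=\sum_a(\psi_aG_adv-d\psi_a\wedge G_av).
\]

It remains to estimate the kernel. The kernel of $J$ is bounded by $Cr(x)^{-n}{\bf 1}_{\{|y-x|<r(x)\}}$. Let $x\in\Omega\cap U_a'$ and $x_s=x-se_a$ with $h\le s\le2h$. If $|y-x_s|<r(x_s)$, then
\[
\rho(y)\ge\tfrac12\rho(x_s)\ge\tfrac12\kappa(h),\qquad \tfrac12r(x_s)\le r(y)\le\tfrac32r(x_s).
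\]
So the kernel of $\psi_aT_aJ$ vanishes when $\rho(y)<\kappa(h)/2$, and is otherwise bounded by a constant times
\[
\frac{1}{h\,r(y)^n}\int_h^{2h}{\bf 1}_{\{|y-x+se_a|<2r(y)\}}\,ds .
\]
This expression is at most $4h^{-1}r(y)^{1-n}$, and its integral with respect to $x$ is at most $2^n|B|$. Multiplying these two bounds proves \eqref{eq3-5}.
\end{proof}

\begin{theorem}\label{t-comp}
On every bounded domain of class $C^0$ the de Rham complex has the compactness property. In particular, in every degree $d$ has closed range, the Poincar\'e inequality holds on $\Z^{k\perp}\cap V$, the space $\Hf^k$ has finite dimension, and $L$ has discrete spectrum.
\end{theorem}

\begin{proof}
By \eqref{eq3-2} and \eqref{eq3-5}, each $S_h$ is a Hilbert--Schmidt operator. Apply Lemma \ref{lem-abs}.
\end{proof}

\section{Remainder estimates in Weyl's law}\label{sec4}

We count eigenvalues by integrating the spectral function, treating a boundary layer and the interior in turn. Let $f_0$ be the indicator function of $[-1,1]$, and let $f_\gamma(s)=(1-s^2)_+^\gamma$ for $\gamma>0$. Set
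\[
I_p(\gamma)=(2\pi)^{-p}\int_{\R^p}f_\gamma(|\xi|)\,d\xi,\qquad
\E_k^\gamma(x,\lambda)=\sum_{u_j\in W^k}f_\gamma(\omega_j/\lambda)|u_j(x)|^2 .
\]
Thus $I_n(0)=c_n$. We write $\E=\sum_k\E_k^0$, and $\E_k^\perp$ for the part of $\E^0_k$ coming from $u_j\in\Z^{k\perp}$. The integrals of $\E_k^0$ and $\E_k^\perp$ over $\Omega$ are $M_k(\lambda)$ and $N_k(\lambda)$.

\subsection{The boundary layer}

\begin{lemma}\label{lem-layer}
If $\Omega$ is of class $C^{0,\alpha}$, $0<\alpha\le1$, then for large $\lambda$
\begin{equation}\label{eq4-1}
\int_\Omega\exp(-2\lambda\rho(x))\,\E(x,\lambda)\,dx\lesssim\lambda^{(n-1)/\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi=\exp(-\lambda\rho)$, so that $|\nabla\chi|\le\lambda\chi$. If $Du=\mu u$ with $|\mu|\le\lambda$, then \eqref{eq3-1} gives
\begin{equation}\label{eq4-2}
\|D(\chi u)\|\le2\lambda\|\chi u\| .
\end{equation}
Hence Lemma \ref{lem-abs} applies with $X$ the multiplication by $\chi$. The left side of \eqref{eq4-1} is $\|\chi P_\lambda\|_\HS^2$. By \eqref{eq2-3}, \eqref{eq3-5} and \eqref{eq3-4}, it is bounded by a constant times
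\[
\lambda\int_{\{c\lambda^{-1/\alpha}\le\rho\le1/\lambda\}}\rho^{1-n}\,dx+\lambda^n\int_\Omega\exp(-2\lambda\rho)\,dx .
\]

Split the first integral into shells $s/2<\rho\le s$ with $s$ dyadic. By \eqref{eq3-4}, each shell contributes $O(s^{\alpha+1-n})$. If $\alpha<n-1$, the smallest $s$ dominates the sum. Otherwise $n=2$ and $\alpha=1$, and the number of shells is bounded. In both cases the first term is $O(\lambda^{(n-1)/\alpha})$. The second term is $O(\lambda^{n-\alpha})$ by \eqref{eq3-4}, and
\begin{equation}\label{eq4-3}
\frac{n-1}\alpha-(n-\alpha)=\frac{(1-\alpha)(n-1-\alpha)}\alpha\ge0 .
\end{equation}
This proves the lemma.
\end{proof}

\subsection{The interior}
Away from the boundary we use finite speed of propagation and a Fourier Tauberian argument. The technique is classical for scalar operators; see \cite{Sa01,FL25}. We give the details because we also need a version for $\Z^{k\perp}$.

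\begin{lemma}\label{lem-int}
Let $\Omega$ be of class $C^0$, $0\le\gamma<1$, and $R:=\lambda\rho(x)\ge1$. Then
\begin{align}
\Big|\E_k^\gamma(x,\lambda)-\binom nkI_n(\gamma)\lambda^n\Big|&\le C\lambda^nR^{-1-\gamma},\label{eq4-4}\\
\E_k^\perp(x,\lambda)&\ge\binom{n-1}kc_n\lambda^n-C\lambda^nR^{-1},\label{eq4-5}
\end{align}
where $C$ depends only on $n$ and $\gamma$.
\end{lemma}

\begin{proof}
Let $v$ be a smooth form supported in $B(x,\rho(x)/4)$. For $|t|\le\rho(x)/2$, the free wave $v(t)=\cos(t\sqrt{-\Delta})v$ is smooth and compactly supported in $\Omega$. It therefore solves $v''+Lv=0$, and $\la v(t),u_j\ra=\cos(t\omega_j)\la v,u_j\ra$. By Fourier inversion,
\begin{equation}\label{eq4-6}
\sum_jg(\omega_j/\lambda)|\la v,u_j\ra|^2=(2\pi)^{-n}\int_{\R^n}g(|\xi|/\lambda)|\hat v(\xi)|^2\,d\xi
\end{equation}
for every even, continuous $g\in L_1(\R)$ with $\supp\hat g\subset[-R/2,R/2]$.

We next bracket $f=f_\gamma$ between two such functions. Fix an even Schwartz function $\theta\ge0$ with $\theta(0)>0$, $\int\theta=1$ and $\supp\hat\theta\subset[-\frac12,\frac12]$. Put $\theta_R(s)=R\theta(Rs)$. With $\tau=||s|-1|$, we claim that
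\begin{equation}\label{eq4-7}
|f*\theta_R-f|(s)\lesssim b(s):=R^{-\gamma}(1+R\tau)^{\gamma-2}(1+|s|)^{-n}.
\end{equation}
Indeed, $f*\theta_R(s)-f(s)$ is half the integral of $f(s+t)+f(s-t)-2f(s)$ against $\theta_R(t)$. This second difference is always $O(|t|^\gamma)$, which settles the case $R\tau\le1$. Let $R\tau>1$. The range $|t|>\tau/2$ contributes $O(R^{-\gamma}(R\tau)^{-n-2})$. For $|t|\le\tau/2$ the second difference vanishes if $|s|>1$, and is $O(t^2\tau^{\gamma-2})$ if $|s|<1$. Since $1+|s|\le3R\tau$, \eqref{eq4-7} follows.

We have $b(s+t)\lesssim(1+R|t|)^{n+2}b(s)$ for all $s$ and $t$, so $b*\theta_R$ is comparable to $b$. For a sufficiently large constant $C_1$, the functions $g_\pm=f*\theta_R\pm C_1b*\theta_R$ can thus be used in \eqref{eq4-6} and satisfy
\[
g_-\le f\le g_+,\qquad \int_{\R^n}(g_+-g_-)(|\xi|)\,d\xi\lesssim\int_{\R^n}b(|\xi|)\,d\xi\lesssim R^{-1-\gamma}.
\]
The finite sum $\sum_jf(\omega_j/\lambda)|\la v,u_j\ra|^2$ lies between the right sides of \eqref{eq4-6} for $g_-$ and for $g_+$. Take $v=v_\epsilon\,dx^I$, where $v_\epsilon\ge0$ is an approximate identity at $x$ and $dx^I$ is a coordinate $k$-form. Letting $\epsilon\to0$ and summing over $I$ proves \eqref{eq4-4}.

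For \eqref{eq4-5} take $\gamma=0$. We may assume that $R$ is so large that $0\le g_-(0)\le1$, since for bounded $R$ the claim is trivial. Let
\[
g(s)=g_-(s)-g_-(0)\theta(Rs)/\theta(0),\qquad G(s)=g(s)/s^2 .
\]
Then $g\le f_0$ and $\int_{\R^n}(f_0-g)(|\xi|)\,d\xi\lesssim R^{-1}$. Because $g$ is smooth and even with $g(0)=0$, the function $G$ is continuous and integrable. Also $\hat G''=-\hat g$ and $\hat G$ vanishes at infinity, so $\supp\hat G\subset[-R/2,R/2]$.

We apply \eqref{eq4-6} to $G$ and $dv$. The form $dv$ lies in the span of the $du_j/\omega_j$ with $u_j\in\Z^{k\perp}$, and its coefficients are $\omega_j\la v,u_j\ra$. Therefore
\[
\sum_{u_j\in\Z^{k\perp},\ \omega_j\le\lambda}|\la v,u_j\ra|^2\ge\sum_{u_j\in\Z^{k\perp}}g(\omega_j/\lambda)|\la v,u_j\ra|^2
=(2\pi)^{-n}\int_{\R^n}g(|\xi|/\lambda)\frac{|\xi\wedge\hat v|^2}{|\xi|^2}\,d\xi .
\]
Choose $v$ as before and use $\sum_I|\xi\wedge dx^I|^2=\binom{n-1}k|\xi|^2$ to obtain \eqref{eq4-5}.
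\end{proof}

\subsection{Summary of remainder estimates}

\begin{theorem}\label{t-weyl}
Let $\Omega\subset\R^n$ be bounded and of class $C^{0,\alpha}$, and let $0\le k\le n-1$. As $\lambda\to\infty$,
\begin{equation}\label{eq4-8}
N_k(\lambda)=\binom{n-1}kc_n|\Omega|\lambda^n+
\begin{cases}O(\lambda^{(n-1)/\alpha}),&0<\alpha<1,\\ O(\lambda^{n-1}\log\lambda),&\alpha=1.\end{cases}
\end{equation}
The same formula holds for $M_k$, $0\le k\le n$, with $\binom nk$ in place of $\binom{n-1}k$.
\end{theorem}

\begin{proof}
Integrate $\E_k^0-\binom nkc_n\lambda^n$ over $\Omega$. The region $\rho<1/\lambda$ contributes $O(\lambda^{(n-1)/\alpha}+\lambda^{n-\alpha})$ by Lemma \ref{lem-layer} and \eqref{eq3-4}. By \eqref{eq4-4}, the remaining region contributes at most a constant times
\begin{equation}\label{eq4-9}
\lambda^{n-1}\int_{\{\rho\ge1/\lambda\}}\frac{dx}\rho\lesssim
\begin{cases}\lambda^{n-\alpha},&\alpha<1,\\ \lambda^{n-1}\log\lambda,&\alpha=1,\end{cases}
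\end{equation}
where we have again used \eqref{eq3-4} on dyadic shells. In view of \eqref{eq4-3}, this proves the formula for $M_k$. The formula for $N_k$ follows from \eqref{eq2-1} by induction on $k$.
\end{proof}

\section{Sharpness of the remainder estimates}\label{sec5}

As in the scalar example of \cite{NS05}, we superpose oscillations of the boundary at all scales. To produce low frequencies for $k$-forms, we give each protrusion a cross-section that carries $k$-dimensional cohomology. For $n=3$ and $k=1$ the protrusions resemble short coaxial lines.

\begin{theorem}\label{t-sharp}
Let $0<\alpha<1$ and $0\le k\le n-2$. There are a bounded connected domain $\Omega\subset\R^n$ of class $C^{0,\alpha}$ and a constant $c>0$ such that, for all large $\lambda$,
\begin{equation}\label{eq5-1}
N_k(\lambda)\ge\binom{n-1}kc_n|\Omega|\lambda^n+c\lambda^{(n-1)/\alpha}.
\end{equation}
Consequently, for these $k$, Weyl's law holds on all domains of class $C^{0,\alpha}$ if and only if $\alpha>(n-1)/n$.
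\end{theorem}

\begin{proof}
We begin with the domain. Let $\Sigma$ be the sphere of radius $1/4$ about the origin in $\R^{k+1}\times\{0\}\subset\R^{n-1}$, oriented as the boundary of a disc. On $Q_0=[-\frac12,\frac12]^{n-1}$ put $F(y)=(1-8\dist(y,\Sigma))_+$, and extend $F$ periodically. For a large odd integer $q$, let
\[
\Gamma(x')=\sum_{i\ge0}q^{-\alpha i}F(q^ix')\quad\hbox{on }Q_0,\qquad\Gamma=0\quad\hbox{elsewhere}.
\]
The series vanishes on $\partial Q_0$, and its increments over a distance $\delta$ are at most $\sum_iq^{-\alpha i}\min(1,8q^i\delta)\lesssim\delta^\alpha$. Hence
\[
\Omega=\{x:x'\in(-1,1)^{n-1},\ -1<x_n<\Gamma(x')\}
\]
is of class $C^{0,\alpha}$.

Fix $j\ge0$ and put $w=q^{-j}$, $t=w^\alpha$. Divide $Q_0$ into $w^{1-n}$ cubes $Q$ of side $w$, with centers $x_Q'$. On such a cube, the sum of the terms of $\Gamma$ with $i<j$ differs from its value $c_Q\ge0$ at $x'_Q$ by at most $8\sqrt n\,t\sum_{l\ge1}q^{-(1-\alpha)l}$. The terms with $i>j$ add up to at most $t\sum_{l\ge1}q^{-\alpha l}$. Choose $q$ so that these two bounds total less than $t/10$. Over $Q$ we use the coordinates
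\[
y=(x'-x_Q')/w\in Q_0,\qquad s=(x_n-c_Q)/t .
\]
In them, $\Omega$ contains the points with $x_n>-1$ and $s\le F(y)-\frac1{10}$, and is contained in $\{s<F(y)+\frac1{10}\}$.

We now attach two $k$-forms to each $Q$. Let $\zeta$ be the pullback of the normalized volume form of $\Sigma$ under the nearest-point retraction of the tube $\{y\in Q_0:F(y)>0\}$. It is smooth, bounded and closed, and $\int_\Sigma\zeta=1$. Let $\eta$ be smooth, with $\eta(s)=0$ for $s\le\frac14$ and $\eta(s)=1$ for $s\ge\frac12$. Points of $\Omega$ over $Q$ with $s\ge\frac14$ satisfy $F(y)>\frac3{20}$. Thus $v_Q=\eta(s)\zeta$, extended by zero, is a smooth form on $\Omega$. In the variable $x$ it satisfies $|v_Q|+t|dv_Q|\lesssim w^{-k}$, and its support has measure $O(w^{n-1}t)$.

Define $\phi_Q$ by requiring $\la v,\phi_Q\ra$ to be the mean of
\[
\int_{(\Sigma+p)\times\{s\}}v\qquad\hbox{over }p\in\R^{n-1},\ |p|<\tfrac1{80},\quad \tfrac12<s<\tfrac34 .
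\]
All these spheres lie in $\Omega$, since $F\ge\frac9{10}$ on them. By Fubini's theorem $|\phi_Q|\lesssim w^k/(w^{n-1}t)$, and $\phi_Q$ is supported over $Q$ in a set of measure $O(w^{n-1}t)$. On this set $\rho\le w$, because the points over $\partial Q$ with $s\ge\frac12$ lie outside $\Omega$. Each sphere bounds a compact chain in $\Omega$, obtained by lowering it to $s=-\frac15$ and filling it with a disc. Stokes' theorem, applied after mollification, then shows that $\phi_Q\in\Z^{k\perp}$. Finally,
\begin{equation}\label{eq5-2}
\la v_Q,\phi_Q\ra=1,\qquad \|v_Q\|\,\|\phi_Q\|\le C_2,\qquad\|dv_Q\|\,\|\phi_Q\|\le C_2/t ,
\end{equation}
with $C_2$ independent of $j$ and $Q$.

Given a large $\lambda$, choose the largest $j$ for which $\lambda t\ge2C_2$. Then $t$ is comparable to $1/\lambda$, and $w=t^{1/\alpha}<1/\lambda$. Let $P$ be the projection onto the span of the $u_i\in\Z^{k\perp}$ with $\omega_i\le\lambda$. Since $\phi_Q\in\Z^{k\perp}$,
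\[
1=\la v_Q,\phi_Q\ra\le\|v_Q\|\,\|P\phi_Q\|+\lambda^{-1}\|dv_Q\|\,\|\phi_Q\| .
\]
By \eqref{eq5-2}, this implies $\|P\phi_Q\|\ge\|\phi_Q\|/(2C_2)$. The $\phi_Q$ have disjoint supports in $\{\rho<1/\lambda\}$, so
\[
\int_{\{\rho<1/\lambda\}}\E_k^\perp\,dx=\|P{\bf 1}_{\{\rho<1/\lambda\}}\|_\HS^2\ge\sum_Q\frac{\|P\phi_Q\|^2}{\|\phi_Q\|^2}\gtrsim w^{1-n}\gtrsim\lambda^{(n-1)/\alpha}.
\]
On the other hand, \eqref{eq4-5}, \eqref{eq4-9} and \eqref{eq3-4} give
\[
\int_{\{\rho\ge1/\lambda\}}\E_k^\perp\,dx\ge\binom{n-1}kc_n|\Omega|\lambda^n-C\lambda^{n-\alpha}.
\]
The inequality in \eqref{eq4-3} is strict for $\alpha<1$, so adding these two bounds proves \eqref{eq5-1}. The last assertion follows from \eqref{eq5-1} and Theorem \ref{t-weyl}.
\end{proof}

\section{The surface term on Lipschitz domains}\label{sec6}

In this section $\Omega$ is of class $C^{0,1}$. Following the approach of Brown \cite{Br93} to the scalar heat trace, we compare $\Omega$ with a half-space at almost every boundary point. Two lemmas replace the pointwise kernel bounds available in the scalar case.

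\subsection{Absence of concentration at the boundary}
The proof of the first lemma contains a form of the known $L_2$ trace estimate on Lipschitz domains; cf.\ \cite{Co90}.

\begin{lemma}\label{lem-conc}
For large $\lambda$ and $0<\tau\le1$,
\[
\int_{\{\rho<\tau/\lambda\}}\E(x,\lambda)\,dx\lesssim\tau\lambda^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $v\in V\cap V^*$ and $a\ge1$, and let $\sigma>0$ be small. Set $w=\psi_av$. On $\Omega\cap U_a$ define
\[
w_\sigma=w(\cdot-\sigma e_a),\qquad Hw=\int_0^\sigma\iota_{e_a}w(\cdot-te_a)\,dt .
\]
These forms vanish outside a compact subset of $U_a$, and we extend them by zero to $\Omega$. As in Lemma \ref{lem-S}, $w-w_\sigma=dHw+Hdw$. Hence
\[
\int_{\{0<\Gamma_a(x')-x_n\le\sigma\}}|w|^2\,dx=\|w\|^2-\|w_\sigma\|^2\le2\la w,w-w_\sigma\ra\le4\sigma\|w\|\,\|Dw\| .
\]
Summing over $a$ and using \eqref{eq3-1} and \eqref{eq3-3}, we get for small $\sigma$
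\[
\int_{\{\rho<\sigma\}}|v|^2\,dx\lesssim\sigma\|v\|(\|v\|+\|Dv\|).
\]
Apply this with $\sigma=\tau/\lambda$ and $v=\exp(-\lambda\rho)u$, where $u$ runs through an orthonormal basis of eigenvectors of $D$ in the range of $P_\lambda$. The claim follows from \eqref{eq4-2} and \eqref{eq4-1}.
\end{proof}

\subsection{Comparison with a half-space}
Binomial coefficients with an index out of range are taken to be zero. Put
\[
\beta_k=\binom{n-1}k-\binom{n-1}{k-1},\qquad
\Phi(t)=(2\pi)^{-n}\int_{\R^n}f_\gamma(|\xi|)\cos(2t\xi_n)\,d\xi .
\]

\begin{lemma}\label{lem-blow}
Let $\gamma>0$, and let $p=(x',\Gamma_a(x'))$, where $\Gamma_a$ is differentiable at $x'$. Let $\nu$ be the outer unit normal at $p$, and $\mathbb H=\{y:y\cdot\nu<0\}$. For every $y\in\mathbb H$,
\[
\lim_{\lambda\to\infty}\lambda^{-n}\E_k^\gamma(p+y/\lambda,\lambda)=\binom nkI_n(\gamma)+\beta_k\Phi(|y\cdot\nu|).
\]
\end{lemma}

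\begin{proof}
Let $D_\lambda$ and $D_\infty$ be the operators $d+d^*$ on $\Omega_\lambda=\lambda(\Omega-p)$ and on $\mathbb H$. We complexify and extend all forms by zero to $\R^n$. Every compact subset of $\mathbb H$ eventually lies in $\Omega_\lambda$, and every compact subset of $\R^n\setminus\overline{\mathbb H}$ eventually misses $\Omega_\lambda$.

Given $v\in L_2\Lambda(\R^n)$, let $u_\lambda=(D_\lambda\pm i)^{-1}(v|_{\Omega_\lambda})$. Along a subsequence, $u_\lambda$, $du_\lambda$ and $d^*u_\lambda$ converge weakly to forms $u$, $u'$ and $u''$ vanishing outside $\mathbb H$. Testing with forms compactly supported in $\mathbb H$ gives $du=u'$ there. For $w\in C_0^\infty\Lambda(\R^n)$ we have $\la u_\lambda,dw\ra=\la d^*u_\lambda,w\ra$, and so $\la u,dw\ra=\la u'',w\ra$. Restrictions of such $w$ are dense in the domain of $d$ on $\mathbb H$, so $u$ lies in the domain of $d^*$ and $d^*u=u''$. Thus $u=(D_\infty\pm i)^{-1}(v|_{\mathbb H})$, and the whole family converges weakly. The convergence is strong, because
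\[
\|u_\lambda\|^2=|{\rm Im}\la v,u_\lambda\ra|\to|{\rm Im}\la v,u\ra|=\|u\|^2 .
\]
By the Stone--Weierstrass theorem, $G(D_\lambda)\to G(D_\infty)$ strongly for every continuous $G$ vanishing at infinity.

Choose a radial $\vartheta\in C_0^\infty(\R^n)$ with $\int\vartheta=1$. Take its support so small that $\vartheta(\cdot-y)$ is supported in $\mathbb H$ and $\hat\vartheta(s)\ge\frac12$ for $|s|\le1$; here we regard $\hat\vartheta$ as an even function of the radius. Use orthonormal coordinates in which $\nu$ is the last axis, and set $\vartheta_I=\vartheta(\cdot-y)\,dx^I$. If $-\Delta u=s^2u$ in $\Omega_\lambda$, the mean value formula gives $\la u,\vartheta_I\ra=\hat\vartheta(s)u_I(y)$ for large $\lambda$. Let $G=f_\gamma/\hat\vartheta^2$ on $[-1,1]$ and $G=0$ elsewhere. Then $G$ is continuous, and by scaling
\[
\lambda^{-n}\E_k^\gamma(p+y/\lambda,\lambda)=\sum_I\la G(D_\lambda)\vartheta_I,\vartheta_I\ra\longrightarrow\sum_I\la G(D_\infty)\vartheta_I,\vartheta_I\ra .
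\]

To evaluate the limit, consider the $H^1$ forms on $\R^n$ that are invariant under pullback by the reflection in $\partial\mathbb H$. Their normal components vanish on $\partial\mathbb H$, so their restrictions lie in the domain of $D_\infty$. The operator $d+d^*$ is self-adjoint on these invariant forms, so it coincides with $D_\infty$ under restriction. Hence
\[
\la G(D_\infty)\vartheta_I,\vartheta_I\ra=I_n(\gamma)\pm\Phi(|y\cdot\nu|).
\]
The plus sign holds for the $\binom{n-1}k$ tangential forms $dx^I$, and the minus sign for the $\binom{n-1}{k-1}$ others.
\end{proof}

\subsection{Two-term asymptotics}

\begin{theorem}\label{t-two}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, $0\le k\le n-1$, and $\gamma>0$. As $\lambda\to\infty$,
\begin{align}\label{eq6-1}
\begin{aligned}
\sum_{u_j\in\Z^{k\perp}}&\Big(1-\frac{\omega_j^2}{\lambda^2}\Big)_+^\gamma=\binom{n-1}kI_n(\gamma)|\Omega|\lambda^n\\
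&+\frac14\left[\binom{n-2}k-\binom{n-2}{k-1}\right]I_{n-1}(\gamma)|\partial\Omega|\lambda^{n-1}+o(\lambda^{n-1}).
\end{aligned}
\end{align}
\end{theorem}

\begin{proof}
First let $\gamma<1$, and put $\mathcal R_\lambda=\lambda^{-n}\E_k^\gamma(\cdot,\lambda)-\binom nkI_n(\gamma)$. By \eqref{eq4-4}, $\lambda\int\psi_0\mathcal R_\lambda\to0$. For $a\ge1$,
\begin{equation}\label{eq6-2}
\lambda\int_\Omega\psi_a\mathcal R_\lambda\,dx=\int\!\!\int_0^\infty(\psi_a\mathcal R_\lambda)(x',\Gamma_a(x')-s/\lambda)\,ds\,dx' .
\end{equation}
By Rademacher's theorem and Lemma \ref{lem-blow}, for a.e.\ $x'$ and all $s>0$ the integrand tends to
\[
\beta_k\,\psi_a(x',\Gamma_a(x'))\,\Phi\big(s/\sqrt{1+|\nabla\Gamma_a(x')|^2}\big).
\]

We justify passing to the limit in \eqref{eq6-2}. On the support of $\psi_a$, $\lambda\rho$ is comparable to $s$ by \eqref{eq3-3}. If $\lambda\rho\ge1$, then \eqref{eq4-4} bounds the integrand by $Cs^{-1-\gamma}$. If $\lambda\rho<1$, then $\E_k^\gamma(x,\lambda)\le\E_k^0(x,1/\rho)\lesssim\rho^{-n}$, again by \eqref{eq4-4}. Dominated convergence therefore applies on $\{s\ge\tau\}$ for each $\tau>0$. The region $\{s<\tau\}$ contributes $O(\tau)$, uniformly in large $\lambda$, by Lemma \ref{lem-conc}.

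Now $\Phi(t/2)$ is a multiple of the Fourier transform of $(1-\xi_n^2)_+^{\gamma+(n-1)/2}$, and so is integrable. Fourier inversion gives $\int_0^\infty\Phi=\frac14I_{n-1}(\gamma)$. Summing the limits of \eqref{eq6-2} over $a$, we obtain
\[
\sum_{u_j\in W^k}f_\gamma(\omega_j/\lambda)=\binom nkI_n(\gamma)|\Omega|\lambda^n+\frac{\beta_k}4I_{n-1}(\gamma)|\partial\Omega|\lambda^{n-1}+o(\lambda^{n-1}).
\]
As in \eqref{eq2-1}, the left side is $\dim\Hf^k$ plus the left sides of \eqref{eq6-1} for $k$ and $k-1$. Induction on $k$ and Pascal's rule yield \eqref{eq6-1}.

For $\gamma\ge1$, use the identity
\[
f_\gamma(s)=C_\gamma\int_0^1f_{1/2}(s/\tau)\,\tau^2(1-\tau^2)^{\gamma-3/2}\,d\tau
\]
and integrate \eqref{eq6-1} for the order $1/2$, with $\tau\lambda$ in place of $\lambda$. The remainder for that order is locally bounded, so its integral is $o(\lambda^{n-1})$.
\end{proof}

\section{Examples}\label{sec7}

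We conclude by taking $n=3$. The subscript $0$ denotes the closure of $C_0^\infty$ in the corresponding graph norm.

\subsection{The scalar Laplacians}
The function $N_0$ counts positive Neumann eigenvalues, and $N_2$ counts Dirichlet eigenvalues. For $k=0$, Theorems \ref{t-weyl} and \ref{t-sharp} recover \eqref{eq1-3} and its sharpness. The bracket in \eqref{eq6-1} equals $1$ for $k=0$ and $-1$ for $k=2$, in agreement with \cite{FL25}.

\subsection{The Maxwell operator}
In degrees $1$ and $2$, Theorem \ref{t-comp} states that
\[
H(\curl)\cap H_0(\Div)\qquad\hbox{and}\qquad H_0(\curl)\cap H(\Div)
\]
embed compactly in $L_2(\Omega)^3$ on every bounded domain of class $C^0$. The operators $\curl$ on $H(\curl)$ and on $H_0(\curl)$ are adjoint to each other, so $N_1$ counts the frequencies of \eqref{eq1-1}. Thus
\[
N(\lambda)=\frac{|\Omega|}{3\pi^2}\lambda^3+
\begin{cases}O(\lambda^{2/\alpha})&\hbox{in the class }C^{0,\alpha},\ \alpha<1,\\ O(\lambda^2\log\lambda)&\hbox{in the Lipschitz class.}\end{cases}
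\]
By Theorem \ref{t-sharp}, there is a cavity of class $C^{0,2/3}$ for which \eqref{eq1-2} is false.

\subsection{Black-body radiation}
For $k=1$ the bracket in \eqref{eq6-1} vanishes. Write
\[
\frac s{\exp(s)-1}=\int_0^\infty(\tau^2-s^2)_+\,m(\tau)\,d\tau .
\]
By Taylor's formula in the variable $s^2$, this holds with a function $m$ that is $O(\tau^{-2})$ at the origin and decays exponentially. For $\gamma=1$, the remainder in \eqref{eq6-1} is $O(\lambda^2)$ on all of $(0,\infty)$ and $o(\lambda^2)$ at infinity. Dominated convergence then shows that the thermal energy of any Lipschitz cavity has no surface correction:
\[
\sum_j\frac{\omega_j}{\exp(\omega_j/T)-1}=\frac{\pi^2}{15}|\Omega|T^4+o(T^3),\qquad T\to\infty .
\]

\begin{remark}{\rm
The compactness property and the order of growth of $N_k$ are unchanged when the inner products on the $W^k$ are replaced by equivalent ones. Indeed, $\dim(\Z^k/\B^k)$ does not involve the inner products, and the positive frequencies are the min-max values of $\|dv\|/\dist(v,\Z^k)$. Theorem \ref{t-comp} therefore extends to bounded, measurable, uniformly positive definite permittivities and permeabilities. The asymptotic formulas, however, are proved here only in the vacuum, and so do not contain the variable-coefficient results of \cite{BF07,Fi14}. We also do not know whether the logarithm in \eqref{eq4-8} can be removed.
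}\end{remark}

\end{document}
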